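\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fL}{\mathfrak L}
\newcommand{\bn}{\mathbf n}
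\newcommand{\bk}{\mathbf m}
\newcommand{\Ihara}{\mathbin{\circledast}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Tens}{\operatorname{Tens}}

\title{On the asymptotic freeness of the\\ cyclotomic motivic Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the motivic multiple zeta values of level $N$ and fixed weight $w$ span a space of dimension asymptotic to $(\varphi(N)/2)^w$, as $N$ tends to infinity through integers divisible by $2$ or $3$. Thus the Deligne--Goncharov bound is sharp to leading order at these levels, and Brown's theorem holds to leading order over all cyclotomic fields.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The motivic fundamental groupoid of $\mathbb G_m\setminus\mu_N$ was constructed by Deligne and Goncharov in \cite{DG}. Its periods are the multiple zeta values of level $N$,
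\[
 \sum_{0<k_1<\dots<k_r}\frac{\epsilon_1^{k_1}\cdots\epsilon_r^{k_r}}{k_1^{n_1}\cdots k_r^{n_r}},
 \qquad \epsilon_1,\dots,\epsilon_r\in\mu_N,
\]
of weight $n_1+\dots+n_r$ and depth $r$. The groupoid carries an action of a free graded Lie algebra $\fu_N$, the Lie algebra of a motivic Galois group. The image $\fg_N$ of this action is the \emph{cyclotomic motivic Lie algebra}. Let $\cZ_w(N)$ be the $\Q$-span of the motivic multiple zeta values of level $N$ and weight $w$. For $N\geq3$, counting the generators of $\fu_N$ gives the Deligne--Goncharov bound
\begin{equation}\label{eq:DG-bound}
 \dim\cZ_w(N)\leq D(w,N),\qquad
 \sum_{w\geq0}D(w,N)t^w=\frac1{1-(\varphi(N)/2+\nu)t+(\nu-1)t^2},
\end{equation}
where $\varphi$ is Euler's function and $\nu=\nu(N)$ is the number of primes dividing $N$.

The basic question is whether this bound is attained, that is, whether $\fg_N$ is free on the generators of $\fu_N$. For $N=1$ freeness is Brown's half of the Deligne--Drinfeld conjecture, whose other half was recently proved by OpenAI \cite{OpenAI,WillwacherDD}. The main results for general $N$ are the following.

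\begin{theorem}[Brown \cite{Brown}, Deligne \cite{Deligne}, Hirose \cite{Hirose}, Goncharov \cite{Goncharov}]\label{thm:known}
The map $\fu_N\to\fg_N$ is an isomorphism if $N=1$ or if $N$ is a power of $2$ or of $3$. It is not an isomorphism if $N\geq5$ is prime.
\end{theorem}

The positive cases concern only two towers of fields. The failure at prime level is large: asymptotically, at least a sixth of the periods of weight two are missing. Zhao \cite[Conjecture~1]{Zhao} conjectured that the bound is attained whenever $N$ is not a power of a prime $\geq5$. To our knowledge, not even the leading term of $\dim\cZ_w(N)$ for general $w$ was known as $N$ runs over the even integers. We determine it.

\begin{theorem}\label{thm:main}
Fix $w\geq1$. For all $N\geq3$ divisible by $2$ or $3$,
\[
 \dim\cZ_w(N)=\Bigl(\frac{\varphi(N)}2\Bigr)^{w}\Bigl(1+O_w\Bigl(\frac1{\log\log N}\Bigr)\Bigr).
\]
The same formula holds for $D(w,N)$ and for $w\dim(\fg_N)_w$. It remains true if $\fg_N$ is replaced by the Lie algebra generated by any admissible family.
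\end{theorem}

An admissible family is any system of Lie polynomials with the same depth-one coefficients as the motivic generators, see Definition~\ref{def:admissible}. For $N=1$, Willwacher \cite{Willwacher} showed that Brown's theorem holds for every such system, and we work in the same generality.

The group of all roots of unity in a cyclotomic field has even order. So the theorem applies to every cyclotomic field, and almost all of the periods that are missing at a prime level $q$ are recovered at level $2q$, without enlarging the field.

\begin{corollary}\label{cor:fields}
Fix $w\geq1$ and let $K$ run through the cyclotomic fields. Among the effective motivic periods of weight $w$ of mixed Tate motives over $\mathcal O_K$, consider the linear combinations of motivic multiple zeta values at roots of unity of $K$. The ratio of the dimension of this subspace to that of the whole space tends to $1$ as $[K:\Q]\to\infty$.
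\end{corollary}

We also prove an exact statement, valid in all weights at once.

\begin{theorem}\label{thm:exact}
Let $p\in\{2,3\}$ and $N=p^sM\geq3$, with $s\geq1$ and $p\nmid M$. In any admissible family, take all generators of weight $\geq2$, together with the generators of weight one that vanish at level $pM$. These elements freely generate a free Lie algebra. In particular, for every $w$,
\[
 \dim\cZ_w(N)\geq\bigl\lfloor(1-p^{1-s})\varphi(N)/2\bigr\rfloor^{w}.
\]
\end{theorem}

The two theorems together give the leading term in every fixed depth. Let $z(w,r,N)$ be the dimension of the span of the motivic multiple zeta values of level $N$, weight $w$ and depth $\leq r$, taken modulo $2\pi i$ and modulo lower depth.

\begin{corollary}\label{cor:depth}
Fix $r\geq1$. If $w\geq r$ and $N\geq3$ is divisible by $2$ or $3$, then
\[
 z(w,r,N)\sim\binom{w-1}{r-1}\Bigl(\frac{\varphi(N)}2\Bigr)^{r}\qquad\text{as }w+N\to\infty .
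\]
\end{corollary}

The positive cases of Theorem~\ref{thm:known} are all proved by showing that a matrix is $p$-adically invertible, for $p=2$ or $3$. Our proof of Theorem~\ref{thm:exact} is an adaptation of that method. The use of words with all letters in one residue class is due to Deligne \cite{Deligne}, and the use of unipotence modulo $p$ in weight one follows Hirose \cite{Hirose}. The method does not reach Theorem~\ref{thm:main}. The leading term there comes entirely from the generators of weight one, and if $N=2M$ with $M$ prime to $6$, then Theorem~\ref{thm:exact} covers none of them.

The proof of Theorem~\ref{thm:main} is archimedean. We insert a complex parameter $\lambda$ in the distribution relation at $p$, the true relation being $\lambda=1$. At $\lambda=0$ freeness is evident. By the maximum principle, the relevant operator then has few small singular values at \emph{some} point of the unit circle. Finally, its spectrum is almost the same at \emph{all} points of the unit circle, because a rational matrix of small height whose determinant is not a $p$-adic unit has few fixed points modulo $N$. The idea of bounding a kernel by combining traces of polynomials with a lower bound for a determinant is taken from L\"uck's proof of his approximation theorem \cite{Luck}.

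\begin{remark}\label{rem:sharp}
Neither the error term nor the hypothesis on $N$ can be omitted from Theorem~\ref{thm:main}. The bound \eqref{eq:DG-bound} is strict for infinitely many even $N$, so Zhao's conjecture is false as an exact statement. It also fails by a positive proportion whenever $\varphi(N)/N$ stays above a constant larger than $\sqrt{2/3}$. See Example~\ref{ex:weight-two}. We do not determine the levels at which the bound is exactly attained, nor the leading term for $N$ prime to $6$. As with Brown's theorem, the lower bounds concern motivic values. For the complex numbers they would follow from the period conjecture.
\end{remark}

\subsection*{Declaration of AI usage}
The results and the text of this paper were produced by an AI model. No proof relies on a machine computation.

\section{Recollections on the cyclotomic motivic Lie algebra}\label{sec:background}

Throughout, $N\geq3$ and $A=\Z/N\Z$. We write $A[m]$ for the $m$-torsion subgroup of $A$, and we identify $A$ with $\mu_N$ by $a\mapsto\zeta^a$, where $\zeta=e^{2\pi i/N}$.

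\subsection{Polynomials}
Let $\Q\langle x,y_A\rangle$ be the free associative algebra on letters $x$ and $y_a$, $a\in A$. The \emph{weight} of a word is its length, and its \emph{depth} is the number of letters different from $x$. We write $[v]H$ for the coefficient of a word $v$ in a polynomial $H$. Put
\[
 e_{n,a}=\ad_x^{n-1}(y_a),\qquad e_n(f)=\sum_{a\in A}f(a)e_{n,a}
\]
for $n\geq1$ and a function $f$ on $A$. By Lazard elimination \cite{Reutenauer}, the $e_{n,a}$ freely generate an associative subalgebra.

\subsection{The Ihara action and the Ihara bracket}
Let $\fL$ be the space of Lie polynomials $\psi$ with $[x]\psi=0$. For $a\in A$, let $\psi_a$ be obtained from $\psi$ by the substitution $y_b\mapsto y_{a+b}$. Define a derivation $d_\psi$ and an operator on $\Q\langle x,y_A\rangle$ by
\[
 d_\psi(x)=0,\qquad d_\psi(y_a)=[y_a,\psi_a],\qquad \psi\Ihara H=\psi H+d_\psi(H).
\]
The Ihara bracket $\{\psi,\chi\}=\psi\Ihara\chi-\chi\Ihara\psi$ makes $\fL$ a Lie algebra, and $\Ihara$ is an action of $\fL$ on $\Q\langle x,y_A\rangle$. Both are homogeneous for weight and depth.

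\subsection{Leading coefficients}
The \emph{leading coefficient} of an element $\psi\in\fL$ of weight $n$ is the function $f(a)=[x^{n-1}y_a]\psi$. The depth-one part of $\psi$ is then $e_n(f)$.

For $n\geq2$, let $V_n$ be the space of functions $f:A\to\Q$ such that
\begin{align}
 f(-a)&=(-1)^{n-1}f(a),\label{eq:parity}\\
 f(ma)&=m^{n-1}\sum_{b\in A[m]}f(a+b)\qquad(m\mid N)\label{eq:distribution}
\end{align}
for all $a\in A$. Define $V_1$ in the same way, except that \eqref{eq:distribution} is imposed only when $ma\neq0$, and that we require $f(0)=0$. Put $V=\bigoplus_{n\geq1}V_n$, with $V_n$ in weight $n$. We say that $f$ \emph{vanishes at level} $N_0$, for $N_0\mid N$, if it vanishes on $A[N_0]$.

\begin{definition}\label{def:admissible}
An \emph{admissible family} is a weight-preserving linear map $\sigma:V\to\fL$ such that $\sigma(f)$ has leading coefficient $f$, for all $n$ and all $f\in V_n$.
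\end{definition}

An admissible family extends to a homomorphism $\sigma:\Lie(V)\to\fL$ from the free Lie algebra. The tensor algebra $\Tens(V)$ then acts on $\Q\langle x,y_A\rangle$, and we obtain the \emph{orbit map}
\begin{equation}\label{eq:orbit}
 \begin{gathered}
 \Theta:\Tens(V)\longrightarrow\Q\langle x,y_A\rangle,\\
 \Theta(f_1\otimes\dots\otimes f_r)=\sigma(f_1)\Ihara\bigl(\cdots\Ihara(\sigma(f_r)\Ihara1)\bigr).
 \end{gathered}
\end{equation}

\subsection{The motivic family}
Let $\Gamma\subset\Q(\mu_N)^\times\otimes\Q$ be spanned by the numbers $1-\zeta^a$, $a\neq0$. Consider the category of mixed Tate motives over $\Q(\mu_N)$ whose Kummer subquotients have classes in $\Gamma$. Let $\cH$ be its graded ring of effective motivic periods, and let $\fu_N$ be the graded Lie algebra of its unipotent Galois group. Then $\cA=\cH/(2\pi i)$ is the graded dual of the enveloping algebra of $\fu_N$, and $\cH\cong\cA[2\pi i]$. The space $\cZ_w(N)\subset\cH_w$ is spanned by the motivic iterated integrals from $0$ to $1$ attached to the words of weight $w$, where $x$ stands for $dt/t$ and $y_a$ for $dt/(t-\zeta^a)$.

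The following is the only further motivic input that we use.

\begin{theorem}[Deligne--Goncharov]\label{thm:DG}
We have $\dim V_1=\varphi(N)/2+\nu-1$, and $\dim V_n=\varphi(N)/2$ for $n\geq2$. There are an isomorphism $\fu_N\cong\Lie(V)$ and an admissible family $\sigma$ such that $\fg_N=\sigma(\Lie(V))$, and such that the class in $\cA$ of the iterated integral attached to a word $v$ is the linear form $u\mapsto[v]\Theta(u)$ on $\Tens(V)$.
\end{theorem}

\begin{proof}[Reference]
The freeness of $\fu_N$ and its action by Ihara's formula are in \cite[Sections~2 and~5]{DG}. That the leading coefficients identify $\fu_N^{\mathrm{ab}}$ with $V$ is \cite[Th\'eor\`eme~6.8]{DG}. Any graded lift of $\fu_N^{\mathrm{ab}}$ to $\fu_N$ then gives $\sigma$. For the dual formulation in terms of iterated integrals see \cite[Sections~1--3]{Hirose} and \cite[Section~2]{Glanois}.
\end{proof}

In particular $D(w,N)=\dim\cH_w=\sum_{j\leq w}\dim\Tens(V)_j$. If $\Theta_w$ denotes the weight $w$ part of the orbit map of the motivic family, then
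\begin{equation}\label{eq:sandwich}
 \rk\Theta_w\leq\dim\cZ_w(N)\leq D(w,N)-\dim\ker\Theta_w ,
\end{equation}
since the image of $\cZ_w(N)$ in $\cA_w$ is the annihilator of $\ker\Theta_w$.

\section{The free algebra and coefficient functions}\label{sec:coordinates}

\subsection{The leading part of the orbit map}
Fix $1\leq r\leq w$. For a field $k$, let $\cE(k)$ be the space of families $\Phi=(\Phi_\bn)$ of functions $\Phi_\bn:A^r\to k$, indexed by the compositions $\bn=(n_1,\dots,n_r)$ of $w$ into positive parts. We use this space in two ways. It contains the tensors $f_1\otimes\dots\otimes f_r$ of functions on $A$, with $f_i$ placed in weight $n_i$. In particular $(V^{\otimes r})_w\subset\cE(\Q)$. It is also identified with a space of polynomials, by
\[
 \Phi\longleftrightarrow\sum_{\bn}\sum_{a\in A^r}\Phi_\bn(a)\,e_{n_1,a_1}\cdots e_{n_r,a_r}.
\]
Define $T:\cE(k)\to\cE(k)$, for arbitrary functions $f_i$, by
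\[
 T(f_1\otimes\dots\otimes f_r)=e_{n_1}(f_1)\Ihara\bigl(\cdots\Ihara(e_{n_r}(f_r)\Ihara1)\bigr).
\]

\begin{lemma}[Reduction to leading terms]\label{lem:leading}
Let $\sigma$ be an admissible family and $W\subset V$ a graded subspace.
\begin{enumerate}[label=(\roman*)]
\item The kernel of $\sigma:\Lie(W)\to\fL$ is contained in $\ker\Theta$, and
\[
 \dim\bigl(\ker\Theta\cap\Tens(W)_w\bigr)\leq\sum_{r=1}^w\dim\bigl(\ker T\cap(W^{\otimes r})_w\bigr).
\]
\item We have $\dim T\bigl((V^{\otimes r})_w\bigr)\leq z(w,r,N)\leq\sum_{j\leq r}\dim(V^{\otimes j})_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $u\in\Lie(W)$ we have $\Theta(u)=\sigma(u)\Ihara1=\sigma(u)$. For $\Phi\in V^{\otimes r}$, the polynomial $\Theta(\Phi)$ equals $T\Phi$ plus terms of depth $>r$. Hence the shortest nonzero tensor component of an element of $\ker\Theta$ lies in $\ker T$. Filtering the kernel by tensor length gives (i).

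For (ii), take the motivic family, and let $\Theta_{\leq r}$ be $\Theta_w$ followed by the projection to depth $\leq r$. Then $z(w,r,N)=\rk\Theta_{\leq r}-\rk\Theta_{\leq r-1}$, which is the dimension of $\Theta_{\leq r}(\ker\Theta_{\leq r-1})$. This space contains $T((V^{\otimes r})_w)$. The upper bound holds because $\Theta_{\leq r}$ kills all tensors of length $>r$.
\end{proof}

\subsection{The insertion formula}
Define $S:\cE(k)\to\cE(k)$ by $S(f\otimes H)=e_n(f)\Ihara H$, where $f$ is a function placed in weight $n$ and $H$ is a word of length $r-1$ in the $e_{m,a}$. Let $S_j$ be the corresponding operator acting on the arguments $j,\dots,r$ only. Then
\begin{equation}\label{eq:factorization}
 T=S_1S_2\cdots S_r .
\end{equation}
For $1\leq i<r$, define $g_i^\pm\in\mathrm{GL}_r(\Z)$ by
\begin{align*}
 g_i^+a&=(a_{i+1}-a_i,\ a_1,\dots,\widehat{a_{i+1}},\dots,a_r),\\
 g_i^-a&=(a_i-a_{i+1},\ a_1,\dots,\widehat{a_i},\dots,a_r).
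\end{align*}
These matrices and their inverses have entries in $\{0,\pm1\}$.

\begin{proposition}\label{prop:insertion}
There are integers $c_i^\pm(\bk,\bn)$, independent of $N$, such that
\begin{equation}\label{eq:insertion}
 (S\Phi)_\bk(a)=\Phi_\bk(a)+\sum_{i=1}^{r-1}\sum_{\pm}\sum_\bn c_i^\pm(\bk,\bn)\,\Phi_\bn(g_i^\pm a).
\end{equation}
\end{proposition}

\begin{proof}
The concatenation $e_n(f)H$ gives the first term. The derivation acts on one letter of $H$ at a time, by
\[
 d_{e_n(f)}(e_{m,a})=\sum_{b\in A}f(b)\sum_{j=0}^{m-1}\binom{m-1}{j}\,[e_{1+j,a},\,e_{n+m-1-j,\,a+b}].
\]
Thus it inserts a new index $a+b$ immediately after or before an old index $a$, with coefficient an integer multiple of $f(b)$. The two cases give the terms with $g_i^+$ and $g_i^-$.
\end{proof}

\begin{example}[Weight two]\label{ex:weight-two}
For $w=r=2$ the formula reads
\[
 (T\Phi)(a,b)=\Phi(a,b)+\Phi(b-a,a)-\Phi(a-b,b),
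\]
and $\Theta=T$ on $V_1\otimes V_1$. Let $\Phi\in\Lambda^2V_1$ and put $(u_1,u_2,u_3)=(a,-b,b-a)$. Since $\Phi$ is even in each argument, the right side becomes
\begin{equation}\label{eq:three-term}
 \Phi(u_1,u_2)+\Phi(u_2,u_3)+\Phi(u_3,u_1),\qquad u_1+u_2+u_3=0 .
\end{equation}
This function of $u$ is alternating, and invariant under $u\mapsto-u$. The group $\mathfrak S_3\times\{\pm1\}$ acts freely on all but $O(N)$ of the triples $u$. Therefore
\[
 \dim\ker\Theta_2\geq\frac{\varphi(N)^2}8-\frac{N^2}{12}-O(N).
\]
This is Goncharov's dihedral symmetry argument \cite{Goncharov}. With \eqref{eq:sandwich} it gives the failure by a positive proportion mentioned in Remark~\ref{rem:sharp}.

Next let $N=2q$ with $q\equiv1\pmod 8$ prime, so that $A=\Z/2\times\Z/q$. Let $f$ and $g$ be supported on $\{0\}\times(\Z/q)^\times$, where they equal $1$ and the Legendre symbol respectively. Both lie in $V_1$, because $-1$ and $2$ are squares modulo $q$. Take $\Phi=f\otimes g-g\otimes f$. If all $u_i$ lie in the support, the sum \eqref{eq:three-term} telescopes to zero. Otherwise one $u_i$ is zero or two of them are odd, and each term vanishes. So the bound \eqref{eq:DG-bound} is strict for these $N$. See \cite{Hirose} for more on weight two.
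\end{example}

\subsection{Words in one residue class}
From now on $p\in\{2,3\}$ is a fixed prime dividing $N$, and $B=1+pA$. The restriction on $p$ is used only through the identity
\begin{equation}\label{eq:cover}
 A\setminus pA=B\cup(-B).
\end{equation}
Each $g_i^\pm$ maps $B^r$ bijectively onto $pA\times B^{r-1}$. So on $B^r$, the sum in \eqref{eq:insertion} involves only values of $\Phi$ whose first argument lies in $pA$.

\begin{lemma}\label{lem:deconcat}
If $\Phi$ vanishes whenever one of its arguments lies in $pA$, then $T\Phi=\Phi$ on $B^r$.
\end{lemma}

\begin{proof}
The operators $S_{j+1},\dots,S_r$ do not involve the $j$-th argument. Hence the element $\Psi=S_{j+1}\cdots S_r\Phi$ vanishes whenever that argument lies in $pA$. By \eqref{eq:insertion}, $S_j\Psi=\Psi$ on $B^r$. Now use \eqref{eq:factorization}.
\end{proof}

\section{Reduction modulo \texorpdfstring{$p$}{p}}\label{sec:modp}

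This section is needed only for Theorem~\ref{thm:exact} and Corollary~\ref{cor:depth}. Write $N=p^sM$ with $p\nmid M$. Let $W_n=V_n$ for $n\geq2$, and let $W_1\subset V_1$ consist of the functions vanishing on $A[pM]=p^{s-1}A$. Every $f\in W_n$ satisfies
\begin{equation}\label{eq:p-distribution}
 f(pa)=p^{n-1}\sum_{b\in A[p]}f(a+b)\qquad\text{for all }a\in A .
\end{equation}
Indeed, in the excluded case $n=1$, $pa=0$, both sides are zero. Let $\overline W_n\subset\F_p^A$ be the reduction of the saturated lattice $W_n\cap\Z^A$. It has the same dimension as $W_n$.

\subsection{The degree filtration}
Let $P=A[p^{s-1}]\subset pA$, the cyclic group generated by $pM$. Consider a nonzero $\F_p$-valued function on a union of $P^r$-cosets in $A^r$. Its \emph{degree} is the least $\delta\geq0$ such that every product of $\delta+1$ difference operators along elements of $P^r$ kills it. The zero function has degree $-\infty$, and the degree of a family $(\Phi_\bn)$ is the largest degree of its members.

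On each coset, in coordinates $t_i\in\Z/p^{s-1}$, the products $\prod_i\binom{t_i}{j_i}$ with $0\leq j_i<p^{s-1}$ form a basis of the functions. Those with $\sum_ij_i\leq\delta$ span the functions of degree $\leq\delta$. So the degree filtration on a product set is the tensor product of the filtrations on the factors. By its definition, the degree is preserved by $\mathrm{GL}_r(\Z)$.

\begin{lemma}\label{lem:degree-drop}
If $0\neq f\in\overline W_n$, then $\deg(f|_{pA})<\deg(f|_B)$. In particular $f|_B\neq0$.
\end{lemma}

\begin{proof}
Let $\delta=\deg f$. By \eqref{eq:parity} and \eqref{eq:cover}, it suffices to show that $\deg(f|_{pA})<\delta$. For $n\geq2$ this is clear, since $f|_{pA}=0$ by \eqref{eq:p-distribution}.

Let $n=1$, and let $\tau$ be translation by $M$. Then $\tau^p$ generates the translations by $P$, and $(\tau-1)^p=\tau^p-1$ in characteristic $p$. Thus $(\tau-1)^{p(\delta+1)}f=0$. Iterating \eqref{eq:p-distribution} gives
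\[
 \bigl((\tau^p-1)^{p^{s-1}-1}f\bigr)(a)=\sum_{b\in P}f(a+b)=f(p^{s-1}a)=0,
\]
so $p^{s-1}\geq\delta+2$. Equation \eqref{eq:p-distribution} itself says that
\[
 f(pa)=\bigl((\tau-1)^{(p-1)p^{s-1}}f\bigr)(a).
\]
Applying $(\tau-1)^\delta$ in the variable $a$, we obtain
\[
 \bigl((\tau^p-1)^\delta f\bigr)(pa)=\bigl((\tau-1)^{\delta+(p-1)p^{s-1}}f\bigr)(a).
\]
The exponent on the right is at least $\delta+(p-1)(\delta+2)\geq p(\delta+1)$. Hence $(\tau^p-1)^\delta f$ vanishes on $pA$, as required.
\end{proof}

\subsection{Triangularity}
\begin{proposition}\label{prop:exact}
The map $T$ is injective on $(W^{\otimes r})_w$, for all $r$ and $w$.
\end{proposition}

\begin{proof}
It suffices to show that $\Phi\mapsto(T\Phi)|_{B^r}$ is injective on $(\overline W{}^{\otimes r})_w$. By \eqref{eq:insertion}, the restriction of $S\Psi$ to $B^r$ depends only on the restriction of $\Psi$ to $A\times B^{r-1}$. By \eqref{eq:factorization} and induction on $r$, we are reduced to the following claim. If $\Psi=\sum_\alpha f_\alpha\otimes H_\alpha$ is nonzero, with $f_\alpha\in\overline W$ and with the $H_\alpha$ families of functions on $B^{r-1}$, then $(S\Psi)|_{B^r}\neq0$.

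Restriction to $B$ is injective on $\overline W$ by Lemma~\ref{lem:degree-drop}. So we may take the $f_\alpha$ from a weight-homogeneous basis whose restrictions to $B$ have linearly independent classes in the associated graded space for the degree. Then
\[
 \deg(\Psi|_{B^r})=\max_\alpha\bigl(\deg(f_\alpha|_B)+\deg H_\alpha\bigr).
\]
By Lemma~\ref{lem:degree-drop}, the restriction of $\Psi$ to $pA\times B^{r-1}$ has strictly smaller degree. Hence on $B^r$ the sum in \eqref{eq:insertion} has smaller degree than the first term, and cannot cancel it.
\end{proof}

\section{Deforming the distribution relation}\label{sec:deformation}

We now work in $\cE=\cE(\C)$ with the standard Hermitian norm, $\|\Phi\|^2=\sum_{\bn,a}|\Phi_\bn(a)|^2$. In this section and the next, all constants, including implied ones, depend only on $w$. We put
\[
 h=(\log N)^{1/4}
\]
and assume that $N$ is sufficiently large in terms of $w$. In particular $h\geq24$.

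\subsection{The relations as operators}
For an integer $m$, let $\pi_m$ be the operator $(\pi_mf)(a)=f(ma)$ on $\C^A$. For a prime $q\mid N$ we have $\|\pi_qf\|^2=q\,\|f|_{pA}\|^2$ if $q=p$, and in general $\|\pi_qf\|^2=q\,\|f|_{qA}\|^2$. The operator
\[
 E_q=q^{-1}\pi_q\pi_q^*
\]
is the orthogonal projection given by averaging over $A[q]$, and $E_q\pi_q=\pi_q$. Relation \eqref{eq:distribution} for $m=q$ and all $a$ says that $(q^{-n}\pi_q-E_q)f=0$.

On $\cE$, write $\pi_{m,i}$ and $E_{q,i}$ for these operators acting on the $i$-th argument. On the component indexed by $\bn$, put
\[
 J_i=1-(-1)^{n_i-1}\pi_{-1,i},\qquad
 C_{q,i}(\lambda)=q^{-n_i}\pi_{q,i}-\lambda E_{q,i}\qquad(\lambda\in\C).
\]
We deform only the relation at $p$. Define
\[
 R(\lambda):\cE\longrightarrow\cE^{\oplus(1+2r)},\qquad
 R(\lambda)\Phi=\bigl(T\Phi,\ (J_i\Phi)_i,\ (C_{p,i}(\lambda)\Phi)_i\bigr).
\]

\begin{lemma}\label{lem:bounds}
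There are constants $0<c_0<c_1$ such that $\|R(\lambda)\|\leq c_1$ for $|\lambda|\leq1$, and $\|R(0)\Phi\|\geq c_0\|\Phi\|$ for all $\Phi\in\cE$.
\end{lemma}

\begin{proof}
The matrices $g_i^\pm$ permute $A^r$, so $\|T\|=O(1)$ by \eqref{eq:factorization} and \eqref{eq:insertion}. The upper bound follows.

Let $\cE_0$ be the common kernel of the $J_i$ and the $\pi_{p,i}$. It is the common kernel of $2r$ commuting orthogonal projections: the $J_i/2$, and the multiplications by the indicator functions of the conditions $a_i\in pA$. If $\Phi_0$ is the orthogonal projection of $\Phi$ to $\cE_0$, it follows that
\[
 \|\Phi-\Phi_0\|=O(\|R(0)\Phi\|).
\]
By \eqref{eq:cover} and Lemma~\ref{lem:deconcat},
\[
 2^{-r/2}\|\Phi_0\|\leq\|\Phi_0|_{B^r}\|\leq\|T\Phi_0\|\leq\|T\Phi\|+\|T\|\,\|\Phi-\Phi_0\|.
\]
Together these give $\|\Phi\|=O(\|R(0)\Phi\|)$.
\end{proof}

\subsection{The other small primes}
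The space $\cE$ has dimension of order $N^r$, whereas we need an error term that is small compared with $\varphi(N)^r$. For this reason we also impose the relations at the other small primes. Let $Q$ be the set of primes $q\mid N$ with $q\neq p$ and $q\leq h$, and put
\[
 G=\sum_{q\in Q}\sum_{i=1}^rC_{q,i}(1)^*C_{q,i}(1),\qquad Z=\ker G .
\]
Let $\Pi$ be the orthogonal projection onto $Z$.

\begin{lemma}\label{lem:gap}
We have $\|G\|\leq4rh$ and $G\geq\frac1{12}(1-\Pi)$. Moreover $\dim Z=O(\varphi(N)^r)$.
\end{lemma}

\begin{proof}
First consider one variable and one weight $n$. Put $U_q=1-q^{-n}\pi_q$, so that the operator $C_q=q^{-n}\pi_q-E_q$ equals $-E_qU_q$. Since $\|q^{-n}\pi_q\|\leq2^{-1/2}$, the operator $U_q$ is invertible, and
\[
 \tfrac1{12}E_q\leq(1-2^{-1/2})^2E_q\leq C_qC_q^*\leq4E_q .
\]
So the nonzero eigenvalues of $C_q^*C_q$ lie in $[\frac1{12},4]$.

For distinct primes $q$ and $q'$, the operator $\pi_q$ commutes with both $\pi_{q'}$ and $\pi_{q'}^*$. Indeed, these operators are tensor products over the primary components of $A$, and on each component at least one of the commuting operators $\pi_q$, $\pi_{q'}$ is unitary. Hence the summands of $G$ commute. This proves the first two assertions.

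Let $U=\prod_{q\in Q}U_q$. By the same commutation, $C_qf=0$ is equivalent to $E_qUf=0$. So the common kernel of the $C_q$ is isomorphic to that of the $E_q$. By the Chinese remainder theorem, the latter has dimension $N\prod_{q\in Q}(1-1/q)$. Therefore
\[
 \dim Z=\binom{w-1}{r-1}\Bigl(\varphi(N)\prod_{q\mid N,\ q\notin Q}(1-1/q)^{-1}\Bigr)^r .
\]
The product is bounded. The prime $p$ contributes at most $2$. The primes between $h$ and $h^4=\log N$ contribute $O(1)$ by Mertens' theorem. The remaining primes exceed $\log N$ and number at most $\log_2N$, so they also contribute $O(1)$.
\end{proof}

\subsection{A good point on the unit circle}
For $|\lambda|=1$ define the positive semidefinite operator
\[
 \Delta(\lambda)=R(\lambda)^*R(\lambda)+G
\]
on $\cE$. By the preceding lemmas there is a constant $c_2\geq1$ such that $\|\Delta(\lambda)\|\leq c_2h$.

\begin{proposition}\label{prop:good-point}
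There exists $\lambda_0$ with $|\lambda_0|=1$ such that $\Delta(\lambda_0)$ has $O(\varphi(N)^r/\log h)$ eigenvalues in $[0,1/h]$, counted with multiplicity.
\end{proposition}

\begin{proof}
Let $\Phi_1,\dots,\Phi_d$ be an orthonormal basis of $Z$. The vector
\[
 R(\lambda)\Phi_1\wedge\dots\wedge R(\lambda)\Phi_d
\]
is a polynomial in $\lambda$. Its norm is the product of the singular values of $R(\lambda)|_Z$. At $\lambda=0$ this product is at least $c_0^d$, by Lemma~\ref{lem:bounds}. By the maximum principle, it is at least $c_0^d$ at some point $\lambda_0$ of the unit circle.

Let $Y$ be the span of the eigenvectors of $\Delta(\lambda_0)$ with eigenvalues in $[0,1/h]$, and put $m=\dim Y$. For $\Phi\in Y$, Lemma~\ref{lem:gap} gives
\[
 \|R(\lambda_0)\Phi\|^2+\tfrac1{12}\|\Phi-\Pi\Phi\|^2\leq\|\Phi\|^2/h .
\]
Since $h\geq24$, we have $\|\Pi\Phi\|^2\geq\|\Phi\|^2/2$. Thus $\Pi Y\subset Z$ has dimension $m$, and
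\[
 \|R(\lambda_0)\Pi\Phi\|\leq(1+\sqrt{12}\,c_1)h^{-1/2}\|\Phi\|\leq c_3h^{-1/2}\|\Pi\Phi\|
\]
for a constant $c_3$. By the min-max principle, at least $m$ singular values of $R(\lambda_0)|_Z$ are at most $c_3h^{-1/2}$. The others are at most $c_1$. Hence
\[
 c_0^d\leq(c_3h^{-1/2})^m\,c_1^{\,d-m},
 \qquad\text{that is,}\qquad
 m\log\bigl(c_1h^{1/2}/c_3\bigr)\leq d\log(c_1/c_0).
\]
Since $d=O(\varphi(N)^r)$, the proposition follows.
\end{proof}

\section{Traces and rotation of the parameter}\label{sec:traces}

We now move from the unknown point $\lambda_0$ to the point $\lambda=1$.

\subsection{Monomials}
For an integer $r\times r$ matrix $g$, let $\pi_g$ be the operator $(\pi_gF)(a)=F(ga)$ on $\C^{A^r}$. Call $g$ \emph{elementary} if it has one of the following two forms.
\begin{itemize}
\item It lies in $\mathrm{GL}_r(\Z)$, and both $g$ and $g^{-1}$ have entries in $\{0,\pm1\}$.
\item It multiplies one coordinate by a prime $q\leq h$ and fixes the others.
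\end{itemize}
A \emph{monomial of length $\ell$} is a formal product of $\ell$ factors $\pi_g$ or $\pi_g^*$ with $g$ elementary, regarded also as an operator. Let $v_p$ be the $p$-adic valuation. We give $\pi_g$ the \emph{charge} $v_p(\det g)$ and $\pi_g^*$ the charge $-v_p(\det g)$. The charge of a monomial is the sum of the charges of its factors.

\begin{lemma}[Charged monomials have small trace]\label{lem:charged}
If $X$ is a monomial of length $\ell$ and nonzero charge, then $0\leq\tr X\leq2(rh^2)^\ell N^{r-1}$.
\end{lemma}

\begin{proof}
The trace counts the sequences $a^{(0)},\dots,a^{(\ell)}$ in $A^r$ with $a^{(\ell)}=a^{(0)}$ such that
\[
 a^{(j)}=g_ja^{(j-1)}\qquad\text{or}\qquad g_ja^{(j)}=a^{(j-1)},
\]
according as the $j$-th factor is $\pi_{g_j}$ or $\pi_{g_j}^*$. Given $a^{(j-1)}$, there are at most $h$ choices for $a^{(j)}$. So there are at most $h^\ell$ sequences with a given starting point.

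Put $\gamma_j=g_j$ in the first case and $\gamma_j=g_j^{-1}\in\mathrm{GL}_r(\Q)$ in the second. There is an integer $1\leq t_j\leq h$ such that $t_j\gamma_j$ is an integer matrix with entries bounded by $h$ and
\[
 t_ja^{(j)}=(t_j\gamma_j)\,a^{(j-1)} .
\]
Namely, take $t_j=1$ in the first case and $t_j=|\det g_j|$ in the second. Put $t=t_1\cdots t_\ell$ and $\gamma=\gamma_\ell\cdots\gamma_1$. Then the integer matrix $t(\gamma-1)$ annihilates $a^{(0)}$, and its entries are bounded by $2(rh)^\ell$.

The charge of $X$ is $v_p(\det\gamma)$. As it is nonzero, $\gamma\neq1$, and $t(\gamma-1)$ has a nonzero entry $c$. The row containing $c$ gives a linear congruence with at most $\gcd(c,N)N^{r-1}$ solutions in $A^r$. So there are at most $2(rh)^\ell N^{r-1}$ starting points.
\end{proof}

\subsection{Comparison of spectra}
For an integer $k\geq1$ and $|\lambda|=1$, put
\[
 F_k(\lambda)=\tr\Bigl[\Bigl(1-\frac{\Delta(\lambda)}{c_2h}\Bigr)^{k}\Bigr].
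\]

\begin{proposition}\label{prop:rotation}
There is a constant $c_4$ such that $|F_k(\lambda)-F_k(1)|\leq h^{c_4k}N^{r-1}$ for all $k\geq1$ and $|\lambda|=1$.
\end{proposition}

\begin{proof}
View operators on $\cE$ as block matrices indexed by the compositions $\bn$. We claim that each block of $1-\Delta(\lambda)/(c_2h)$ is a sum of $O(h)$ terms $\alpha\lambda^jX$, where $\alpha=O(1)$ is independent of $\lambda$ and $X$ is a monomial of length $O(1)$ and charge $-j$.

The operator $T^*T$ involves only unimodular matrices, by \eqref{eq:factorization} and \eqref{eq:insertion}, and so do the $J_i^*J_i$. The operator $G$ involves only primes different from $p$. All of these give terms with $j=0$ and charge zero. It remains to consider, for $|\lambda|=1$,
\[
 C_{p,i}(\lambda)^*C_{p,i}(\lambda)
 =p^{-2n_i}\pi_{p,i}^*\pi_{p,i}+E_{p,i}
 -\lambda\,p^{-n_i}\pi_{p,i}^*E_{p,i}
 -\lambda^{-1}p^{-n_i}E_{p,i}\pi_{p,i}.
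\]
Since $E_{p,i}=p^{-1}\pi_{p,i}\pi_{p,i}^*$ has charge zero, the four terms have charges $0$, $0$, $-1$, $1$. This proves the claim.

Expanding the $k$-th power expresses $F_k(\lambda)$ as a sum of $h^{O(k)}$ terms $\alpha\lambda^j\tr X$, where $|\alpha|\leq h^{O(k)}$ and $X$ has length $O(k)$ and charge $-j$. The terms with $j=0$ do not depend on $\lambda$. Lemma~\ref{lem:charged} bounds all the others.
\end{proof}

\subsection{The kernel estimate}
\begin{proposition}\label{prop:kernel}
For $1\leq r\leq w$ and all $N\geq3$ divisible by $2$ or $3$,
\[
 \dim\bigl(\ker T\cap(V^{\otimes r})_w\bigr)=O_w\Bigl(\frac{\varphi(N)^r}{\log\log N}\Bigr).
\]
\end{proposition}

\begin{proof}
We may assume that $N$ is large. Take $k=\lceil h^3\rceil$, and take $\lambda_0$ as in Proposition~\ref{prop:good-point}. On $[0,c_2h]$ the function $\xi\mapsto(1-\xi/(c_2h))^k$ has values in $[0,1]$. It equals $1$ at $\xi=0$, and it is at most $e^{-h/c_2}$ for $\xi\geq1/h$. Propositions~\ref{prop:rotation} and~\ref{prop:good-point} therefore give
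\begin{align*}
 \dim\ker\Delta(1)\leq F_k(1)&\leq F_k(\lambda_0)+h^{c_4k}N^{r-1}\\
 &\leq O\Bigl(\frac{\varphi(N)^r}{\log h}\Bigr)+O\bigl(e^{-h/c_2}N^r\bigr)+h^{c_4k}N^{r-1}.
\end{align*}
Since $\log N=h^4$, we have $h^{c_4k}=N^{o(1)}$. We also have the standard estimate $N/\varphi(N)=O(\log\log N)=O(\log h)$. So the last two terms are absorbed in the first, and
\[
 \dim\ker\Delta(1)=O\bigl(\varphi(N)^r/\log\log N\bigr).
\]

Let $V_n^0\subset V_n$ consist of the functions that satisfy \eqref{eq:distribution} for all primes $m\mid N$ and all $a\in A$. Then $V_n^0=V_n$ for $n\geq2$, while $V_1^0$ has codimension at most $\nu$ in $V_1$. An element of $\ker T\cap((V^0)^{\otimes r})_w$ is killed by $R(1)$ and by $G$, hence by $\Delta(1)$. Finally, $((V^0)^{\otimes r})_w$ has codimension $O(\nu\,\varphi(N)^{r-1})$ in $(V^{\otimes r})_w$. This is within the error term, because $\nu\leq\log_2N$.
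\end{proof}

\section{Proofs of the main results}\label{sec:proof}

Put $b=\varphi(N)/2$ and $\varepsilon=1/\log\log N$. Note that $\nu/b=O(\varepsilon)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:DG},
\begin{equation}\label{eq:count}
 \dim(V^{\otimes r})_w=\binom{w-1}{r-1}b^r\bigl(1+O_w(\varepsilon)\bigr).
\end{equation}
The term $r=w$ dominates. So both $\dim\Tens(V)_w$ and $D(w,N)$ equal $b^w(1+O_w(\varepsilon))$. By Witt's formula, the same is true of $w\dim\Lie(V)_w$.

Let $\sigma$ be any admissible family. Lemma~\ref{lem:leading}(i) and Proposition~\ref{prop:kernel} show that
\[
 \dim\ker\Theta_w=O_w(\varepsilon b^w),
\]
and that the same bound holds for the weight $w$ part of the kernel of $\sigma:\Lie(V)\to\fL$. This proves the assertion about the Lie algebra generated by $\sigma$, and in particular about $\fg_N$. For the motivic family, \eqref{eq:sandwich} gives the assertion about $\cZ_w(N)$.
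\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fields}]
Write $K=\Q(\mu_N)$ with $N$ even. The cyclotomic units have finite index in $\mathcal O_K^\times$, so $\mathcal O_K^\times\otimes\Q\subset\Gamma$. Hence the effective motivic periods of weight $w$ over $\mathcal O_K$ form a subspace of $\cH_w$. Its dimension is at least $(b-1)^w$, since the unit group has rank $b-1$. By Theorem~\ref{thm:main}, $\cZ_w(N)$ has codimension $O_w(\varepsilon b^w)$ in $\cH_w$. Intersecting the two subspaces gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Let $W$ be as in Section~\ref{sec:modp}. By Proposition~\ref{prop:exact} and Lemma~\ref{lem:leading}(i), the orbit map is injective on $\Tens(W)$, and $\sigma$ is injective on $\Lie(W)$. This is the first assertion. By \eqref{eq:sandwich}, it follows that $\dim\cZ_w(N)\geq(\dim W_1)^w$.

The space $W_1$ is the kernel of the restriction map from $V_1$ to the corresponding space at level $pM$. If $pM\geq3$, the target has dimension $p^{1-s}b+\nu-1$, so $\dim W_1\geq(1-p^{1-s})b$. If $pM=2$, the target has dimension one, and $\dim W_1\geq b-1=\lfloor(1-2^{1-s})b\rfloor$.
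\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:depth}]
Put $\beta=\binom{w-1}{r-1}b^r$. Lemma~\ref{lem:leading}(ii), Proposition~\ref{prop:kernel} and \eqref{eq:count} give
\[
 z(w,r,N)=\beta\bigl(1+O_w(\varepsilon)\bigr).
\]
We also need an estimate that is uniform in $N$. Consider the compositions of $w$ that have fewer than $r$ parts, or that have $r$ parts one of which equals $1$. Their number is $O_r(1/w)$ times $\binom{w-1}{r-1}$. Moreover $\dim V_1\leq2b$. So the upper bound in Lemma~\ref{lem:leading}(ii) is $\beta(1+O_r(1/w))$. By Proposition~\ref{prop:exact}, $T$ is injective on the span of the tensors all of whose factors have weight at least $2$, so the lower bound has the same form. Thus
\[
 z(w,r,N)=\beta\bigl(1+O_r(1/w)\bigr).
\]
The second estimate covers all large $w$, and the first covers bounded $w$ and large $N$.
\end{proof}

\end{document}
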